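\documentclass[12pt]{amsart}
\usepackage[a4paper, total={15cm, 21cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ps}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Aut}{Aut}
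\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\osc}{osc}
\setlist[enumerate]{label=(\roman*), itemsep=4pt}

\title[Orbits of endomorphisms in positive characteristic]{On the orbits of endomorphisms of the projective line in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\calclayout

\begin{document}

\begin{abstract}
Let $f$ and $g$ be endomorphisms of the projective line of degree at least $2$, over a field of characteristic $p>0$. We prove that if an orbit of $f$ meets an orbit of $g$ in an infinite set, then $f$ and $g$ have a common iterate, unless both are conjugate to additive polynomials. We also prove the dynamical Mordell--Lang conjecture of D. Ghioca and T. Scanlon for curves in $(\Ps^{1})^{N}$, under any dominant endomorphism. No assumption is made on separability, ramification or isotriviality.
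\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. By an endomorphism of $\Ps^{1}$ we mean a non-constant rational function over $k$. We write $fg$ for $f\circ g$, we call $f$ \textit{linear} if it has degree $1$, and we set
\[\cO_{f}(a)=\{f^{n}(a);\;n\geq0\}.\]

Over the complex numbers, having a common iterate can be detected in several ways. If $f$ is non-linear and non-exceptional, a non-linear $g$ shares an iterate with $f$ if and only if it commutes with an iterate of $f$, if and only if it has the same periodic points. See \cite[Proposition 2.2]{Bea25}; A. Beaumont proves there that the maps commuting with an iterate of $f$ form a virtually cyclic semigroup. One expects that a single orbit is already enough. D. Ghioca, T. Tucker and M. Zieve \cite{GTZ08,GTZ12} proved that two non-linear complex polynomials share an iterate as soon as $\cO_{f}(a)\cap\cO_{g}(b)$ is infinite for some $a,b$. F. Pakovich \cite{Pak23} proved the same for the rational functions that he calls tame.

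In characteristic $p$ this statement is false, because of \textit{additive polynomials} $\sum c_{i}z^{p^{i}}$. Examples such as the following are well known; see \cite{CGLN24}.

\begin{example}\label{ex1}
Let $t\in k$ be transcendental over $\F_{p}$, and let $f(z)=z^{p}+z$ and $g(z)=(z-t)^{p}+t$. Then
\[f^{n}(t)=\sum_{i=0}^{n}\binom{n}{i}t^{p^{i}},\qquad g^{n}(2t)=t^{p^{n}}+t.\]
These agree exactly when $n$ is a power of $p$. There is no common iterate, since $g$ is bijective and $f$ is not.
\end{example}

\begin{example}\label{ex2}
Keep the same $f$. Let $Y\subset\mathbb{A}^{2}$ be a curve defined over $\F_{p}$, and let $P\in Y(k)$ have transcendental coordinates. Then $(f,f)^{n}(P)$ lies on the translate $Y+P$ whenever $n$ is a power of $p$. So a curve of large genus can meet an orbit infinitely often.
\end{example}

S. Coccia, D. Ghioca, J. Lee and G. Nam \cite{CGLN24} conjectured that all counterexamples among polynomials come from additive polynomials. We prove this for all rational functions.

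\begin{theorem}\label{theo1}
Let $f,g$ be non-linear endomorphisms of $\Ps^{1}$ such that $\cO_{f}(a)\cap\cO_{g}(b)$ is infinite for some $a,b\in\Ps^{1}(k)$. Then $f^{r}=g^{s}$ for some $r,s\geq1$, unless each of $f$ and $g$ is conjugate to an additive polynomial.
\end{theorem}

We make no claim about the finer predictions of \cite{CGLN24} on how the two additive polynomials are related. The relation that we obtain is in Proposition \ref{additive}.

The diagonal can be replaced by any curve. We say that $f$ is of \textit{additive type} if
\begin{equation}\label{eqadd}
f\pi=\pi\psi,\qquad \pi(z)=\mu(z^{\ell}),
\end{equation}
where $\psi$ is an additive polynomial, $\mu$ is linear and $\ell\geq1$ is prime to $p$. A curve in a product is \textit{transverse} if it is irreducible and dominates each factor.

\begin{theorem}\label{theo2}
Let $f,g$ be non-linear endomorphisms of $\Ps^{1}$, not both of additive type. A transverse curve in $\Ps^{1}\times\Ps^{1}$ which contains infinitely many points of $\cO_{f}(a)\times\cO_{g}(b)$ is invariant under $(f^{r},g^{s})$ for some $r,s\geq1$.
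\end{theorem}

The dynamical Mordell--Lang problem asks for the set of times at which an orbit visits a subvariety. In characteristic $0$ one expects an eventually periodic set, which Example \ref{ex1} rules out here. Following H. Derksen \cite{Der07}, call a subset of $\N$ \textit{$p$-normal} if, up to a finite set, it is a finite union of arithmetic progressions and of sets
\[\N\cap\{c_{0}+c_{1}q^{e_{1}}+\cdots+c_{r}q^{e_{r}};\;e_{1},\cdots,e_{r}\geq0\},\]
where the $c_{i}$ are rational and $q$ is a power of $p$. Ghioca and Scanlon conjectured that return sets have this shape \cite[Conjecture 13.2.0.1]{BGT16}.

\begin{theorem}\label{theo3}
Let $\varphi$ be a dominant endomorphism of $(\Ps^{1})^{N}$, let $a$ be a point and let $C$ be a curve. Then $\{n\geq0\;|\;\varphi^{n}(a)\in C\}$ is $p$-normal. It is eventually periodic if $\varphi=(f_{1},\cdots,f_{N})$, where the $f_{l}$ are non-linear and at most one is of additive type.
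\end{theorem}

In particular, the conjecture holds for every dominant endomorphism of $\Ps^{1}\times\Ps^{1}$. It was known for curves in tori \cite{Ghi19}, and in further cases for semiabelian varieties \cite{CGSZ21}. J. Xie and S. Yang showed that it must be modified for general varieties, and treated maps whose iterates have bounded degree \cite{XY25a}. They also treated products of endomorphisms of curves of pairwise distinct degrees \cite{XY25b}. The content of Theorem \ref{theo3} is the case of equal degrees, where the growth of heights gives no obstruction. We do not treat subvarieties of higher dimension.\\

As in \cite{GTZ08} and \cite{Pak23}, we start from the fact that the iterated preimages of $C$ have components with infinitely many rational points. These components form a tower. By the Mordell conjecture over function fields, either they all have genus at most $1$, or their rational points come from Frobenius.

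The first case is studied in Sections \ref{s3} and \ref{s4}. In characteristic $0$, Pakovich \cite{Pak22} showed that fiber products of small genus force Galois closures of genus at most $1$. We use a form of this principle which is insensitive to wild ramification: a tower of curves of genus at most $1$ lies in a unique maximal one. We then follow the composita of the two towers attached to $f$ and $g$, as in Ritt's sequence \cite[\S4]{Bea25}. The outcome is that $C$ is periodic, or lifts to a coset in an algebraic group. Cosets are treated in Section \ref{s5}. For the additive group, a local estimate produces a Drinfeld module structure, and this turns the problem into a linear recurrence. In Section \ref{s6} we show that the second case only occurs for maps of additive type, by the mechanism of Example \ref{ex2}.

\section{Preliminaries}\label{s2}

\subsection{Curve fields} Let $\Omega$ be an algebraically closed field of transcendence degree $1$ over $k$. A \textit{curve field} is the perfect closure of a subfield $k(X)\subset\Omega$, where $X$ is a smooth projective curve, called a \textit{model}. Two models differ by a power of Frobenius, so the genus and the points of a curve field are well defined. Let $\Omega_{s}$ be the separable closure of one such $k(X)$. If we give each curve field $F$ the model with function field $F\cap\Omega_{s}$, then inclusions of curve fields become separable covers of the same degree. Ramification always refers to these covers.

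We use the inequalities of Hurwitz and Castelnuovo \cite[Chapter 3]{Sti09}:
\begin{itemize}
\item[(H)] If $F\subset F'$, then $\mathrm{genus}(F')-1\geq[F':F](\mathrm{genus}(F)-1)$.
\item[(C)] The genus of $F_{1}F_{2}$ is bounded in terms of the genera of $F_{1},F_{2}$ and the degrees $[F_{1}F_{2}:F_{i}]$.
\end{itemize}

Every $\gamma\in\Aut_{k}(\Omega)$ satisfies $\gamma(\Omega_{s})=\Omega_{s}^{p^{\nu(\gamma)}}$ for a unique integer $\nu(\gamma)$. The homomorphism $\nu$ can be read on any curve field, so it makes sense for $k$-embeddings of curve fields. A curve of genus at least $2$ has finitely many automorphisms. By the theorem of de Franchis and Severi \cite{Kan86}, a function field is separable over only finitely many subfields of genus at least $2$. Hence:
\begin{itemize}
\item[(F)] Let $P,Q$ be curve fields, with $P$ of genus at least $2$. The $k$-embeddings $P\rightarrow Q$ form finitely many orbits under $\Aut_{k}(P)$, and only finitely many have a given value of $\nu$.
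\end{itemize}

Let $f$ be an endomorphism of $\Ps^{1}$, of separable degree $\deg_{s}f$. A \textit{backward orbit} of $f$ is a sequence $(x_{i})_{i\geq0}$ in $\Omega\setminus k$ with $f(x_{i+1})=x_{i}$. We attach to it the perfect closures $E_{i}$ of the fields $k(x_{i})$, and an automorphism $\sigma\in\Aut_{k}(\Omega)$ such that $\sigma(x_{i})=f(x_{i})$ for all $i$. Then
\[\sigma(E_{i+1})=E_{i},\qquad[E_{i+1}:E_{i}]=\deg_{s}f,\qquad\deg f=p^{\nu(\sigma)}\deg_{s}f.\]
For a second endomorphism $g$ we write $y_{j}$, $E'_{j}$ and $\sigma'$. The \textit{locus} of a point with coordinates in $\Omega$ is the smallest subvariety defined over $k$ that contains it.

An extension of curve fields is of \textit{general type} if its Galois closure has genus at least $2$. We say that $f$ is of general type if $E_{1}/E_{0}$ is. If $\deg_{s}f=1$ and $\deg f=q>1$, then $f$ is conjugate to $z^{q}$, by Lang's theorem for $\mathrm{PGL}_{2}$ \cite[Theorem 10.1]{Ste68}.

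\subsection{Constant fields} Let $\F$ be the algebraic closure of $\F_{p}$ in $k$, and let $G=\Aut(k/\F)$. Choose $u\in\Omega\setminus k$, and let $\Omega_{0}$ be the algebraic closure of $\F(u)$ in $\Omega$. It is linearly disjoint from $k$ over $\F$, so $G$ acts on $k\Omega_{0}$ fixing $\Omega_{0}$. A curve field $F$ is \textit{constant} if it is generated by $k$ and $F\cap\Omega_{0}$. The field $k\Omega_{0}$ is the union of the constant curve fields. It is Galois over each of them, and ramified only over points defined over $\F$.

We recall a standard consequence of (F).
\begin{itemize}
\item[(R)] Let $X$ be a curve over $\F$, and let $X_{k}\rightarrow Y$ be a dominant morphism to a curve of genus at least $2$. Then $Y$ has a form over $\F$, and for any such form the morphism is defined over $\F$.
\end{itemize}
Indeed, the quotient and the morphism have finitely many conjugates under $G$. So a curve field $P\subset k\Omega_{0}$ of genus at least $2$ is constant, and any $k$-embedding $P\rightarrow k\Omega_{0}$ maps $P\cap\Omega_{0}$ into $\Omega_{0}$.

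\begin{lemma}\label{constant}
Let $f$ be of general type, with a backward orbit contained in $k\Omega_{0}$. After a change of coordinate, $f$ is defined over $\F$ and $x_{0}\in\Omega_{0}$.
\end{lemma}

\begin{proof}
Let $E\supset E_{0}$ be a constant curve field. For large $i$ the degree $[EE_{i}:E_{i}]$ does not depend on $i$, so $EE_{i}$ and $E_{i+1}$ are linearly disjoint over $E_{i}$. The conjugates of $E_{i+1}$ over $E_{i}$ are then conjugates over $E$. Hence the Galois closure $P_{i}$ of $E_{i+1}/E_{i}$ lies in $k\Omega_{0}$. By (R), $P_{i}$ is constant, and so is the fixed field $E_{i}$ of $\Gal(P_{i}/E_{i})$.

Fix a large $i$, and change the coordinate so that $x_{i+1}\in\Omega_{0}$. Since $\sigma(P_{i+1})=P_{i}$, (R) gives $f(x_{i+1})=\sigma(x_{i+1})\in\Omega_{0}$. So $f\in\F(z)$ and $x_{0}\in\Omega_{0}$.
\end{proof}

\subsection{Heights and rational points} Let $K$ be an infinite finitely generated subfield of $k$. The prime divisors of a normal projective model of $K$ define absolute values and a Weil height $h$, and $K$ has finitely many elements of bounded height (see \cite[\S3]{BHPT24}). If $f$ is linear, then $h(f^{n}(a))=O(n)$. If $f$ is non-linear and $\cO_{f}(a)$ is infinite, then $1+h(f^{n}(a))\asymp(\deg f)^{n}$. On a transverse curve $C$ we have $1+h(x)\asymp1+h(y)$. So for non-linear maps and infinite orbits,
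\begin{equation}\label{eqheight}
(f^{m}(a),g^{n}(b))\in C\quad\Longrightarrow\quad(\deg f)^{m}\asymp(\deg g)^{n}.
\end{equation}

\begin{theorem}[Grauert, Samuel \cite{Sam66}]\label{samuel}
Let $X$ be a smooth projective curve of genus at least $2$ over $K$, with $X(K)$ infinite. After a finite extension of $K$, the curve $X$ is isomorphic to a curve $X_{0}$ defined over a finite field $\F_{q}$, and $X_{0}(K)$ is a finite union of orbits of the Frobenius map $\Fr_{q}$.
\end{theorem}

\subsection{Linear recurrences} A \textit{Skolem set} is the set of zeros of a linear recurrence sequence with values in a field of characteristic $p$. Eventually periodic sets are Skolem sets. The class is stable under $T\mapsto n_{0}+rT$. It is stable under finite unions, by multiplying sequences, and under finite intersections, by forming $u_{n}+tv_{n}$ with $t$ an indeterminate.

\begin{theorem}[Derksen \cite{Der07}]\label{derksen}
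Every Skolem set is $p$-normal.
\end{theorem}

\section{Towers of curves of genus at most one}\label{s3}

\subsection{Hulls} Let $\cM$ be a perfect field with $k\subsetneq\cM\subset\Omega$. We call $\cM$ \textit{large} if it is not a curve field, and \textit{thin} if all its curve subfields have genus at most $1$. A \textit{tower} is a strictly increasing infinite sequence of curve fields. Its union is large.

\begin{lemma}\label{hull}
Among the thin fields containing a large thin field $\cM$ there is a largest one $\cH$, called its \emph{hull}. It is the hull of each of its large subfields, and it is Galois over each of them.
\end{lemma}

\begin{proof}
Let $\cM_{1},\cM_{2}\supset\cM$ be thin. Any curve subfield of $\cM_{1}\cM_{2}$ lies in some $F_{1}F_{2}$, where $F_{i}\subset\cM_{i}$ are curve fields containing a common curve field $E\subset\cM$. Let $E'$ be a curve field with $E\subset E'\subset\cM$. By (C), applied to $F_{1}E'$ and $F_{2}E'$, the genus of $F_{1}F_{2}E'$ is bounded independently of $E'$. Its degree over $F_{1}F_{2}$ is unbounded, so $F_{1}F_{2}$ has genus at most $1$ by (H).

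Therefore the compositum $\cH$ of all thin fields containing $\cM$ is thin. It is maximal among thin fields, so it is the hull of any large subfield. An automorphism of $\Omega$ fixing such a subfield preserves its hull.
\end{proof}

We call a hull \textit{affine} if it is Galois over some curve field. This holds if it contains a curve field of genus $1$, since separable covers between curves of genus $1$ are Galois.

\begin{lemma}\label{galois}
If $(E_{i})$ is a tower in an affine hull $\cH$, then $\cH$ is Galois over $E_{i}$ for large $i$.
\end{lemma}

\begin{proof}
The stabilizer of $\cH$ in $\Gal(\Omega/E_{0})$ is open, because $\cH$ is affine. By Lemma \ref{hull} it contains $\bigcap_{i}\Gal(\Omega/E_{i})$. By compactness it contains some $\Gal(\Omega/E_{i})$.
\end{proof}

If $\deg_{s}f\geq2$, the \textit{hull of a backward orbit} of $f$ is the hull $\cH$ of $\bigcup E_{i}$. It is preserved by $\sigma$. If it is affine, then no iterate of $f$ is of general type, by Lemma \ref{galois}. Conversely, if no iterate is of general type, then the Galois closure of $\bigcup E_{i}$ over $E_{0}$ is thin, and its hull $\cH$ is Galois over $E_{0}$.

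\subsection{Affine hulls} In this subsection a \textit{group} is $\Ga$, $\Gm$ or an elliptic curve. An \textit{affine map} between groups is an isogeny, possibly inseparable, followed by a translation. Any isomorphism between the underlying curves is affine, and an automorphism without fixed points is a translation. A \textit{coset} in a product of two groups is a transverse translate of a one-dimensional subgroup.

Let the hull $\cH$ be Galois over a curve field $F$. A point of $F$ is a \textit{cusp} if its inertia groups in $\Gal(\cH/F)$ are infinite. The cusps of a finite extension of $F$ in $\cH$ are the points above the cusps of $F$. Let $U_{F}$ be the complement of the cusps. We call $F$ \textit{flat} if $\cH/F$ is unramified over $U_{F}$.

\begin{proposition}\label{flat}
Let $\cH$ be a hull which is Galois over a curve field $E$. There is a smallest flat extension $\tilde{E}$ of $E$ in $\cH$. For any curve field $F$ between $\tilde{E}$ and $\cH$, the curve $U_{F}$ is a group and $U_{F}\rightarrow U_{\tilde{E}}$ is affine. The extension $\tilde{E}/E$ is Galois, and its Galois group contains no non-trivial translation.
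\end{proposition}

\begin{proof}
We claim that every sufficiently large finite Galois extension $F$ of $E$ in $\cH$ is flat, and that $U_{F}$ is a group. This is clear if $\cH$ contains a field of genus $1$. Otherwise, suppose that $[F:E]>6$, and let $F'\supsetneq F$ be a finite Galois extension of $E$ in $\cH$. By the Hurwitz formula, $F'/F$ has one, two or three branch points. They are permuted by $\Gal(F/E)$, which is too large to preserve a set of three points. Letting $F'$ grow, we see that $\cH/F$ has one or two branch points. So the finite inertia groups of $\cH/E$ form finitely many conjugacy classes, and they inject into $\Gal(F/E)$ when $F$ is large enough. Then $F$ is flat with one or two cusps, which proves the claim.

For such an $F$, a field $L$ between $E$ and $F$ is flat if and only if $\Gal(F/L)$ acts freely on $U_{F}$, that is, by translations. So the fixed field $\tilde{E}$ of the normal subgroup of translations is the smallest flat extension of $E$ in $F$, and it does not depend on $F$. The other assertions follow, since the quotient of a group by finitely many translations is an isogenous group.
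\end{proof}

\begin{corollary}\label{lift}
Let $\deg_{s}f\geq2$, and suppose that a backward orbit of $f$ has an affine hull.
\begin{enumerate}
\item There are a group $A$, an affine map $\psi:A\rightarrow A$, and a quotient $\pi:A\rightarrow A/\Gamma\subset\Ps^{1}$ by a finite group of affine automorphisms, such that $f\pi=\pi\psi$. If $A=\Ga$, this relation has the form \eqref{eqadd} for a suitable origin.
\item Suppose that a backward orbit of $g$ has the same hull, and let $A',\psi',\pi'$ be the corresponding data. The preimage in $A\times A'$ of the locus of $(x_{0},y_{0})$ is a finite union of cosets. If $x_{0}=y_{0}$, then $\pi=\pi'$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{flat} to $E=E_{0}$. Put $\Gamma=\Gal(\tilde{E}/E_{0})$ and $A=U_{\tilde{E}}$, on the model which is separable over $k(x_{0})$. The field $\sigma^{-1}(\tilde{E})$ is flat and contains $E_{0}$, so it contains $\tilde{E}$. Thus $\sigma$ maps $\tilde{E}$ into itself and defines a lift $\psi$ of $f$. Up to a power of Frobenius and an isomorphism, $\psi$ is the map $U_{\sigma^{-1}(\tilde{E})}\rightarrow U_{\tilde{E}}$, so it is affine.

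If $A=\Ga$, then $\Gamma$ embeds in $k^{\times}$, so it is cyclic of order $\ell$ prime to $p$. If $\ell=1$, take a fixed point of $\psi$ as origin. If $\ell>1$, take the fixed point of $\Gamma$. For a generator $\zeta$ of $\Gamma$ we then have $\psi(\zeta z)=\zeta'\psi(z)$, with $\zeta'=\zeta^{\deg\psi}\neq1$. So $\psi(0)=0$ in this case too.

For (ii), let $F=\tilde{E}\tilde{E}'$. The maps from $U_{F}$ to $A$ and $A'$ are affine, so the image of $U_{F}$ is a coset above the locus. The other components of the preimage are its images under $\Gamma\times\Gamma'$. If $x_{0}=y_{0}$, then $\tilde{E}=\tilde{E}'$.
\end{proof}

The finite set $\Ps^{1}\setminus\pi(A)$ is invariant under $f$, so a point with infinite orbit lifts to $A$.

\subsection{Non-affine hulls} A \textit{$d$-chain} is a finite or infinite increasing sequence of curve fields whose steps have degrees between $2$ and $d$. Put $c(d)=12d^{3}$.

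\begin{lemma}\label{symmetry}
Let $N_{0}\subset\cdots\subset N_{n}$ be a $d$-chain of fields of genus at most $1$. Let $\Gamma\subset\Aut_{k}(N_{n})$ be a finite group which preserves each $N_{i}$ and acts faithfully on $N_{0}$. If $\#\Gamma>c(d)$, then $N_{n}/N_{0}$ is Galois.
\end{lemma}

\begin{proof}
Since $\nu$ vanishes on $\Gamma$, this group acts on the models $X_{i}$. If $X_{0}$ has genus $1$ there is nothing to prove. A step from genus $1$ to genus $0$ has between $1$ and $2d$ ramification points, each with a stabilizer of order at most $24$. This would give $\#\Gamma\leq48d\leq c(d)$. So we may assume that all $X_{i}$ are lines.

The first step has between $1$ and $2d-2$ ramification points. The stabilizer of one of them has order greater than $d^{2}$, and it is an extension of a cyclic group of order prime to $p$ by a $p$-group. So $\Gamma$ has a subgroup $V$ of order greater than $d$ which is either cyclic of order prime to $p$, or a $p$-group. Choose coordinates on the $X_{i}$ in which $V$ acts by scalars in the first case, and by translations in the second. Let $\phi$ be a step.

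In the first case the zeros and poles of $\phi$ are $V$-invariant, so $\phi$ is a monomial. In the second case its poles are $V$-invariant, so $\phi$ is a polynomial. Then $\phi(z+w)-\phi(z)-\phi(w)+\phi(0)$ has degree at most $d$ in $w$ and vanishes for $w\in V$. Hence $\phi-\phi(0)$ is additive. In both cases the composition of the steps has the same form and is separable, so it is Galois.
\end{proof}

\begin{proposition}\label{index}
For all $d,D$ there is an integer $B=B(d,D)$ with the following property. Let $E_{0}\subset\cdots\subset E_{B}$ and $M_{0}\subset\cdots\subset M_{B}$ be $d$-chains, the first having steps of general type. Suppose that $M_{0}$ and $F$ are extensions of $E_{0}$ of degree at most $D$, and that $FE_{B}M_{B}$ has genus $0$. Then $[FM_{B}:M_{B}]\leq c(d)$.
\end{proposition}

\begin{proof}
\underline{Step 1}. Suppose first that the two chains are infinite and that every $FE_{i}M_{i}$ has genus $0$. All these fields lie in one hull $\cH$, which is not affine by Lemma \ref{galois}. Let $\cM=\bigcup M_{i}$. We show that $[\cH:\cM]\leq c(d)$.

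If not, there is a finite Galois extension $\cM(\theta)\subset\cH$ of $\cM$ whose group $\Gamma$ has order greater than $c(d)$. For $i\geq i_{0}$, the field $N_{i}=M_{i}(\theta)$ is Galois over $M_{i}$ with group $\Gamma$, and these fields form a $d$-chain. By Lemma \ref{symmetry}, $\cM(\theta)$ is Galois over $N_{i_{0}}$. So is its hull $\cH$, a contradiction. In particular $[FM_{i}:M_{i}]\leq c(d)$ for large $i$.

\underline{Step 2}. Suppose that there is a counterexample for each $B$. Fix $n\leq B$. The fields $F$ and $E_{i},M_{i},FM_{i},FE_{i}M_{i}$, for $i\leq n$, have degree at most $D^{2}d^{2n}$ over $E_{0}$, and their models are lines. Their inclusions are therefore given by a commutative diagram of separable rational functions whose degrees are bounded in terms of $n$. Taking an ultralimit over $B$, we get an infinite diagram of separable rational functions over an ultrapower of $k$, with the same degrees as for almost all $B$.

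Two more properties pass to the limit. The first is that $FM_{i}$ is generated by $F$ and $M_{i}$. It fails when two rational functions have a common right factor of degree at least $2$. The second is that a step $\phi$ is of general type. It fails when there is a map $\varpi$ from a line or a smooth plane cubic such that $\phi\varpi$ is invariant under $\deg(\phi\varpi)$ automorphisms. Each failure is the solvability of a finite system of polynomial equations and inequations. By \L o\'s's theorem, it would occur for almost all $B$.

In each counterexample, $[FM_{i}:M_{i}]\geq[FM_{B}:M_{B}]>c(d)$ for $i\leq B$. So in the limit $[FM_{i}:M_{i}]>c(d)$ for all $i$. This contradicts Step 1, applied over the ultrapower.
\end{proof}

The conclusion remains true if $B$ is increased.

\begin{corollary}\label{close}
Let $(E_{i})$ and $(E'_{j})$ be infinite $d$-chains with steps of general type, contained in the same hull $\cH$.
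\begin{enumerate}
\item For each $D$, the field $E_{0}$ has finitely many extensions of degree at most $D$ in $\cH$.
\item Put $e(i,j)=[E_{i}E'_{j}:E_{i}]$ and $e'(i,j)=[E_{i}E'_{j}:E'_{j}]$. Then $\min(e,e')$ is bounded.
\end{enumerate}
\end{corollary}

\begin{proof}
The hull is not affine, so its curve subfields have genus $0$. Write $c=c(d)$.

(i) Choose $r$ with $2^{r}>c$, and let $B=B(d,D^{r})$. If there were infinitely many such extensions, we could choose $F_{1},\cdots,F_{r}$ among them with $F_{l}\not\subset E_{B}F_{1}\cdots F_{l-1}$ for each $l$. Then $F=F_{1}\cdots F_{r}$ satisfies $[FE_{B}:E_{B}]\geq2^{r}$. This contradicts Proposition \ref{index}, with $M_{i}=E_{i}$.

(ii) Choose $s$ with $2^{s}\geq c^{2}$. Let $D=\max(d^{s},e(0,0),e'(0,0))$ and $B=B(d,D)\geq s$. Note that $e$ is non-increasing in $i$. We claim that
\begin{equation}\label{eqslow}
e(i,j)\geq Dd^{B}\quad\Longrightarrow\quad[E_{i+s}E'_{j}:E_{i}E'_{j}]\leq c.
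\end{equation}
Indeed, $E_{i}E'_{0}$ has degree at most $D$ over $E_{i}$. So the sequence $E_{i}E'_{0}\subset\cdots\subset E_{i}E'_{j}$, with repetitions removed, is a $d$-chain with at least $B$ steps. Apply Proposition \ref{index} to its first $B$ steps, to $E_{i}\subset\cdots\subset E_{i+B}$ and to $F=E_{i+s}$. The claim follows, and it also holds with the two chains exchanged.

Now suppose that $e(i,j)$ and $e'(i,j)$ are both at least $cDd^{B}$, with $i+j$ minimal. Since $e\leq Dd^{j}$ and $e'\leq Dd^{i}$, we have $i,j\geq s$. By \eqref{eqslow} at $(i-s,j)$, we get $[E_{i}E'_{j}:E_{i-s}E'_{j}]\leq c$. Hence
\[e'(i-s,j-s)\geq e'(i-s,j)\geq Dd^{B}.\]
The symmetric form of \eqref{eqslow} gives $[E_{i-s}E'_{j}:E_{i-s}E'_{j-s}]\leq c$. So, in passing from $(i,j)$ to $(i-s,j-s)$, the compositum shrinks by a degree at most $c^{2}$, while each of the two fields shrinks by a degree at least $2^{s}$. Neither $e$ nor $e'$ decreases, which contradicts minimality.
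\end{proof}

\section{A criterion for periodicity}\label{s4}

We now prove Theorem \ref{theo2} for maps of general type whose backward orbits have a common hull.

\begin{proposition}\label{periodic}
Let $f,g$ be of general type, with backward orbits $(x_{i})$ and $(y_{j})$ having the same hull $\cH$. Suppose that the locus $C$ of $(x_{0},y_{0})$ contains infinitely many points of $\cO_{f}(a)\times\cO_{g}(b)$. Then $C$ is invariant under $(f^{r},g^{s})$ for some $r,s\geq1$.
\end{proposition}

\begin{proof}
Let $d=\deg_{s}f$ and $d'=\deg_{s}g$. Let $P$ be the Galois closure of $E'_{2}/E'_{0}$. Let $Q_{D}$ be the Galois closure over $E_{0}$ of the compositum of its extensions of degree at most $D$ in $\cH$. It is a curve field, by Corollary \ref{close} (i).

\underline{Step 1}. \textit{For some $D$, there are infinitely many pairs $(i,j)$, with $d^{i}\asymp d'^{j}$, such that $\sigma^{i}\sigma'^{-j}(P)\subset Q_{D}$.}

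Let the integer $R$ bound $\min(e,e')$. The ratio $e/e'$ is a constant multiple of $d'^{j}/d^{i}$. So for each large $j_{0}$ there is an $i$ with $e'(i,j_{0})\leq R$ and $e(i,j_{0})\leq dR$. As $e'$ is non-increasing in $j$, we can find $j\in[j_{0},j_{0}+2R-2]$ with $e'(i,j)=e'(i,j+2)$. Then $E_{i}E'_{j}$ and $E'_{j+2}$ are linearly disjoint over $E'_{j}$. So the conjugates of $E'_{j+2}$ over $E'_{j}$, which generate $\sigma'^{-j}(P)$, are conjugates over $E_{i}$. Moreover $e(i,j+2)\leq D:=dRd'^{2R}$. Since $\sigma$ preserves $\cH$, we get $\sigma'^{-j}(P)\subset\sigma^{-i}(Q_{D})$.

\underline{Step 2}. Suppose that these pairs give only finitely many embeddings $P\rightarrow Q_{D}$. Then two pairs $(i,j)$ and $(i+r,j+s)$, with $r,s\geq1$, give the same one. This means that
\[\sigma^{i}(x_{i},y_{j})=\sigma^{i+r}(x_{i+r},y_{j+s}).\]
So $(x_{i},y_{j})$ and $(x_{i+r},y_{j+s})$ have the same locus. This locus is invariant under $(f^{r},g^{s})$, and so is its image $C$ under $(f^{i},g^{j})$.

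We assume from now on that there are infinitely many embeddings, and derive a contradiction. By (F), the group $\Aut_{k}(P)$ is infinite, and $i\nu(\sigma)-j\nu(\sigma')$ is unbounded on our pairs.

\underline{Step 3}. \textit{After a change of coordinate, $g$ is defined over $\F$.}

Choose $\gamma\in\Aut_{k}(P)$ with $\nu(\gamma)>0$. Replacing it by a power, we may assume that it centralizes the finite group $\ker\nu$, which contains $\Gal(P/E'_{0})$. Then $\gamma$ preserves every field between $E'_{0}$ and $P$. In particular it preserves the Galois closure $P_{0}$ of $E'_{1}/E'_{0}$, as well as $\sigma'^{-1}(P_{0})$. So $\gamma$ and $\sigma'\gamma\sigma'^{-1}$ are automorphisms of $P_{0}$ with the same value of $\nu$. Since $\nu$ has finite kernel on $\Aut_{k}(P_{0})$, they become equal after $\gamma$ is replaced by a further power.

Write $\gamma(y_{0})=\phi(y_{0})$, where $\phi$ is a non-linear endomorphism of separable degree $1$. The equality says that $g\phi=\phi g$. In a suitable coordinate $\phi(z)=z^{q}$, and then $g\in\F_{q}(z)$.

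\underline{Step 4}. \textit{After a change of the first coordinate, $f$ and $C$ are defined over $\F$.}

Let $\Omega_{0}$ be the algebraic closure of $\F(y_{0})$, and define $Q'_{D}$ like $Q_{D}$, starting from $E'_{0}$. Extend an element of $G$ from $k\Omega_{0}$ to $\Omega$. The extension fixes all $y_{j}$, so it preserves $\cH$ and $Q'_{D}$. The model of $Q'_{D}$ which is separable over $k(y_{0})$ is Galois, and it embeds in $k((y_{0}-\zeta))$ for some $\zeta\in\F$. Its image is therefore stable under the action of $G$ on coefficients. The same is true of the Riemann--Roch spaces of multiples of the polar divisor of $y_{0}$. Their reduced echelon bases must have coefficients in $\F$, so $Q'_{D}$ is constant.

Hence $\cH\subset k\Omega_{0}$. By Lemma \ref{constant}, we may assume that $f\in\F(z)$ and $x_{0}\in\Omega_{0}$. Then $C$ is defined over $\F$.

\underline{Conclusion}. The points $a,b$ have infinite orbits, so they are transcendental over $\F$. If $(f^{m}(a),g^{n}(b))\in C$, this point is a generic point of $C$ over $\F$. Compute the separable degree of $\F(a,b)$ over $\F(f^{m}(a),g^{n}(b))$ through each coordinate. We find that $d^{m}/d'^{n}$ does not depend on $(m,n)$. Inseparable degrees show the same for $m\nu(\sigma)-n\nu(\sigma')$. Comparing two pairs $(m,n)$, we see that $(\nu(\sigma),\nu(\sigma'))$ is a multiple of $(\log d,\log d')$. So $i\nu(\sigma)-j\nu(\sigma')$ is bounded when $d^{i}\asymp d'^{j}$, which contradicts Step 2.
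\end{proof}

\section{Orbits in algebraic groups}\label{s5}

\subsection{Tori and elliptic curves}

\begin{proposition}\label{semiabelian}
Let $A,A'$ be copies of $\Gm$ or elliptic curves, with affine self-maps $\psi,\psi'$ of degree at least $2$. A coset $Z\subset A\times A'$ containing infinitely many points of $\cO_{\psi}(a)\times\cO_{\psi'}(b)$ is invariant under $(\psi^{r},\psi'^{s})$ for some $r,s\geq1$.
\end{proposition}

\begin{proof}
Take fixed points of $\psi,\psi'$ as origins. Then $Z$ has an equation $\lambda(X)=\lambda'(Y)+c$, where $\lambda,\lambda'$ are isogenies to a group $A''$. The algebra $R=\End(A'')\otimes\Q$ is $\Q$, an imaginary quadratic field or a definite quaternion algebra. It carries a Euclidean absolute value with rational square. The elements $\alpha=\lambda\psi\lambda^{-1}$ and $\beta=\lambda'\psi'\lambda'^{-1}$ of $R$ have absolute value greater than $1$.

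Since $a$ has infinite orbit, it is not a torsion point. Apply to the equation an $R$-linear form on $A''(k)\otimes\Q$ that sends $\lambda(a)$ to $1$. We obtain $v,w\in R$ such that $\alpha^{m}=\beta^{n}v+w$ whenever $(\psi^{m}(a),\psi'^{n}(b))\in Z$. So $|\alpha|^{m}-|\beta|^{n}|v|$ is bounded. By Baker's lower bound for linear forms in logarithms \cite[Theorem 3.1]{Bak75}, it vanishes for all but finitely many of these pairs. The remaining pairs have the form $(m_{0}+rt,n_{0}+st)$, for fixed $r,s\geq1$.

The sequence $\lambda\psi^{m_{0}+rt}(a)-\lambda'\psi'^{n_{0}+st}(b)-c$ is a linear recurrence over $\Z$, in a finitely generated abelian group. By the Skolem--Mahler--Lech theorem, it vanishes on an infinite arithmetic progression. So $Z$ contains an infinite orbit of an iterate of $(\psi^{r},\psi'^{s})$, and is invariant under this iterate.
\end{proof}

\subsection{The additive group} Let $\tau(z)=z^{p}$. Additive polynomials form the ring $k\{\tau\}$, in which $\tau c=c^{p}\tau$. We use the rings
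\[k\{\tau\}\subset\Lambda=k\{\tau,\tau^{-1}\}\subset k(\tau)\subset\cD=k((\tau^{-1})).\]
The last two are skew fields, and one-sided ideals of the first two are principal. The ring $\Lambda$ acts on $k$, and an element which vanishes on $\ker\eta$ lies in $\Lambda\eta$. For $\omega\in\cD$ with top term $c\tau^{e}$ we put $\deg\omega=p^{e}$. This is an absolute value, for which $\cD$ is the completion of $\Lambda$. We write $\Lambda_{0}$ and $\cD_{0}$ for the subrings with coefficients in $\F$.

A non-linear $\psi\in k\{\tau\}$ defines a Drinfeld module. Its centralizer $\End(\psi)$ in $k\{\tau\}$ is a finite $\F_{p}[\psi]$-module \cite[Theorem 4.7.8]{Gos96}.

\begin{lemma}\label{centralizer}
If $\zeta\in k(\tau)$ commutes with $\psi$, then $P(\psi)\zeta\in\End(\psi)$ for some non-zero polynomial $P$ over $\F_{p}$.
\end{lemma}

\begin{proof}
Let $\eta\neq0$ generate the left ideal $\{\omega\in\Lambda\;|\;\omega\zeta\in\Lambda\}$. This ideal contains $\eta\psi$, so the finite group $\ker\eta$ is stable under $\psi$. It is therefore killed by some $P(\psi)$, and $P(\psi)\zeta\in\Lambda$. Let $c\tau^{e}$ be the lowest term of this element, and let $\psi_{0}$ be the coefficient of $\tau^{0}$ in $\psi$. If $\psi_{0}\notin\F$, commutation gives $\psi_{0}^{p^{e}}=\psi_{0}$, so $e=0$. If $\psi_{0}\in\F$, multiply $P$ by a large power of the minimal polynomial of $\psi_{0}$.
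\end{proof}

\begin{proposition}\label{additive}
Let $\psi,\psi'$ be additive polynomials of the same degree $q>1$, and let $a,b\in k$ have infinite orbits under $\psi,\psi'$. Let $Z\subset\Ga^{2}$ be a coset, with irreducible equation $\lambda(X)=\lambda'(Y)+c$, where $\lambda,\lambda'\in k\{\tau\}$. Suppose that
\[T=\{n\geq0\;|\;(\psi^{n}(a),\psi'^{n}(b))\in Z\}\]
is infinite. Then there are non-linear $\chi\in\End(\psi)$, $\chi'\in\End(\psi')$ and $\xi\in k\{\tau\}$ such that $\lambda\chi=\xi\lambda$ and $\lambda'\chi'=\xi\lambda'$. Moreover, $T$ is a Skolem set.
\end{proposition}

\begin{proof}
Write $q=p^{r}$, and let $K$ be a finitely generated field over which the data are defined. Solving for one coefficient at a time, we find $u,u'\in\cD^{\times}$ with $\psi u=u\tau^{r}$ and $\psi'u'=u'\tau^{r}$. This normal form goes back to Drinfeld \cite{Dri77}.

\underline{Step 1}. \textit{The element $\theta=u'^{-1}\lambda'^{-1}\lambda u$ lies in $\cD_{0}$.}

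The orbit of $a$ has unbounded height, and it is integral at almost all places of $K$. So it is unbounded for some absolute value, which we extend to $k$. Then $q^{-n}\log^{+}|\psi^{n}(a)|$ converges to some $\kappa>0$, and $q^{-n}\log^{+}|\psi'^{n}(b)|$ also converges.

Choose an infinite subset $I\subset T$ which converges in $\hat{\Z}$. For a sequence $w=(w_{n})_{n\in I}$ in $k$, put
\[\|w\|=\limsup_{n\to\infty}\,\log^{+}|w_{n}^{1/q^{n}}|,\qquad\osc(w)=\limsup_{m,n\to\infty}\,\log^{+}|w_{m}^{1/q^{m}}-w_{n}^{1/q^{n}}|.\]
Both satisfy the ultrametric inequality, and $\osc(w)\leq\|w\|$. For $\omega\in\Lambda$ we have $\|\omega w\|=\deg\omega\cdot\|w\|$. So the separated completion $\mathcal{W}$ of the group of sequences with $\|w\|<\infty$ is a vector space over $\cD$, and $\osc$ extends to it by continuity. We need three facts.

(a) The set $\{\osc=0\}$ is stable under $\cD_{0}$. Indeed, it is a closed subgroup, stable under $\tau^{\pm1}$. It is stable under $\zeta\in\F$, because $\zeta^{1/q^{n}}$ is eventually constant on $I$.

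(b) If $t\in k\setminus\F$, then $\|w\|\leq\max(\osc(w),\osc(tw))$ for all $w\in\mathcal{W}$. To see this, note that $|t^{q^{s}}-t|$ is bounded below for $s\geq1$. This is clear unless $t=\zeta+t'$ with $\zeta\in\F$ and $0<|t'|<1$, in which case it equals $1$ or $|t'|$. Hence $|t^{1/q^{m}}-t^{1/q^{n}}|\rightarrow1$ as $m\neq n$ tend to infinity. For a sequence $w$, put $v_{n}=w_{n}^{1/q^{n}}$. The inequality follows from
\[(t^{1/q^{m}}-t^{1/q^{n}})v_{m}=(t^{1/q^{m}}v_{m}-t^{1/q^{n}}v_{n})-t^{1/q^{n}}(v_{m}-v_{n}),\]
and it extends to $\mathcal{W}$ by continuity.

(c) Let $x=(\psi^{n}(a))$ and $y=(\psi'^{n}(b))$. Then $\osc(u^{-1}x)=\osc(u'^{-1}y)=0$. Indeed, for $\omega\in\Lambda$ and all $n\in\N$, put $v_{n}=\omega(\psi^{n}(a))^{1/q^{n}}$. Then
\[(v_{n+1}-v_{n})^{q^{n+1}}=(\omega\psi-\tau^{r}\omega)(\psi^{n}(a)).\]
By the ultrametric inequality, $\osc(\omega x)\leq\kappa\deg(\omega\psi-\tau^{r}\omega)/q$. The right side tends to $0$ as $\omega\rightarrow u^{-1}$. The same argument applies to $y$.

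Since $I\subset T$, we have $\lambda x=\lambda'y$ in $\mathcal{W}$. So $w=u^{-1}x$ is non-zero and $\osc(w)=\osc(\theta w)=0$. Suppose that $\theta=\theta_{0}+t\tau^{e}+\theta_{1}$, with $\theta_{0}\in\cD_{0}$, $t\notin\F$ and $\deg\theta_{1}<p^{e}$. By (a), $\osc(\tau^{e}w)=0$ and
\[\osc(t\tau^{e}w)=\osc(\theta_{1}w)\leq\|\theta_{1}w\|<\|\tau^{e}w\|.\]
This contradicts (b).

\underline{Step 2}. Let $\cE\subset k(\tau)$ be the skew field generated by $\alpha=\lambda\psi\lambda^{-1}$ and $\beta=\lambda'\psi'\lambda'^{-1}$. Conjugation by $(\lambda u)^{-1}$ sends these to $\tau^{r}$ and $\theta^{-1}\tau^{r}\theta$, so it sends $\cE$ into $\cD_{0}$. Hence any $\omega\in\cE$ with $\deg\omega=1$ has its top coefficient in $\F$. This coefficient also lies in the perfect closure of $K$, so it belongs to the finite field $K\cap\F$.

Thus $\cE$ is discretely valued with finite residue field. Its closure in $\cD$ is locally compact, so it has finite dimension over its center \cite[Chapter I, \S4]{Wei67}. In particular $\cE$ satisfies a polynomial identity. By Kaplansky's theorem \cite{Kap48}, $\cE$ has finite dimension over its own center $L$.

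By Lemma \ref{centralizer}, $L(\alpha)$ is finite over $\F_{p}(\alpha)$. So $L(\alpha)$ and $L$ are global fields. Let $\infty$ be the place defined by $\deg$, and let $L_{\infty}$ be the closure of $L$ in $\cD$. The algebra $\cE\otimes_{L}L_{\infty}$ is simple, so it injects into $\cD$. Hence $L(\alpha)\otimes_{L}L_{\infty}$ is a domain, and $L(\alpha)$ has only one place above $\infty$. This place is a pole of $\alpha$. So the infinite ring $\mathfrak{o}$ of elements of $L$ that are regular away from $\infty$ lies in the integral closure of $\F_{p}[\alpha]$ in $L(\alpha)$.

This integral closure is a finite $\F_{p}[\alpha]$-module. By Lemma \ref{centralizer}, it meets $\lambda\End(\psi)\lambda^{-1}$ in a subgroup of finite index. The same argument applies to $\beta$. So we can choose $\xi\in\mathfrak{o}$, with $\deg\xi>1$, such that
\[\chi=\lambda^{-1}\xi\lambda\in\End(\psi),\qquad\chi'=\lambda'^{-1}\xi\lambda'\in\End(\psi').\]
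Since the equation of $Z$ is irreducible, $\lambda$ and $\lambda'$ have no non-linear common left factor. So $\lambda\mu+\lambda'\mu'=1$ for some $\mu,\mu'\in k\{\tau\}$, and $\xi=\lambda\chi\mu+\lambda'\chi'\mu'\in k\{\tau\}$.

\underline{Conclusion}. As $\psi\in\End(\chi)$, it is integral over $\F_{p}[\chi]$. Likewise $\psi'$ is integral over $\F_{p}[\chi']$. View $k$ as an $\F_{p}[\xi]$-module. The sequence $\lambda\psi^{n}(a)-\lambda'\psi'^{n}(b)-c$ then satisfies a monic linear recurrence over $\F_{p}[\xi]$. It lies in a finitely generated submodule, which is the sum of a free module and a finite one. So $T$ is a finite intersection of Skolem sets.
\end{proof}

\section{Limits of orbits}\label{s6}

Let $\cU$ be a non-principal ultrafilter on a set $I$, and let $k^{\cU}$ be the ultrapower of $k$. In this section $\Omega$ is an algebraically closed subfield of $k^{\cU}$ of transcendence degree $1$ over $k$. Its elements are classes of sequences in $k$, and an algebraic relation between them holds for $\cU$-almost every index. Let $\cL\subset\Omega$ consist of the classes of sequences which take their values in some finitely generated subfield of $k$. It is a perfect field containing $k$.

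A \textit{marked orbit} consists of a non-linear $f$, a point $a$ with infinite orbit, and integers $(n_{\iota})$ tending to infinity along $\cU$, such that $x_{0}=(f^{n_{\iota}}(a))$ lies in $\Omega$. The elements $x_{i}=(f^{n_{\iota}-i}(a))$ form a backward orbit contained in $\cL$. We may replace $f$ by an iterate and $a$ by a forward image without changing $x_{0}$. If $f\pi=\pi\psi$ as in Corollary \ref{lift}, we choose $\tilde{a}\in\pi^{-1}(a)$ and put $\tilde{x}_{i}=(\psi^{n_{\iota}-i}(\tilde{a}))\in A(\cL)$.

A \textit{Frobenius element} is an element of $\Omega\setminus k$ of the form $(t^{p^{j_{\iota}}})$, with $t\in k$ and $j_{\iota}\in\Z$. If $\deg_{s}f=1$, then $x_{0}$ is a Frobenius element in a suitable coordinate.

\begin{lemma}\label{dichotomy}
The field $\cL$ is thin if and only if there is no Frobenius element. If it is not thin, the Frobenius elements together with $\F$ form an algebraically closed field $\Omega_{0}$ of transcendence degree $1$ over $\F$, and $\cL=k\Omega_{0}$. All elements of $\Omega_{0}$ can be written with the same exponents $j_{\iota}$.
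\end{lemma}

\begin{proof}
Let $F\subset\cL$ have genus at least $2$, with model $X$. The inclusion $k(X)\subset\cL$ is a sequence of points of $X$ over a finitely generated field, which is not constant along $\cU$. By Theorem \ref{samuel}, $X$ has a form over a finite field, and almost all these points lie in one Frobenius orbit. A non-constant function defined over the finite field gives a Frobenius element.

Conversely, let $u=(t^{p^{j_{\iota}}})$ be a Frobenius element. The map $s\mapsto(s^{p^{j_{\iota}}})$ embeds the algebraic closure of $\F_{p}(t)$ in $\cL$. Its image is the algebraic closure $\Omega_{0}$ of $\F(u)$, so $\cL$ is not thin. Any curve subfield of $\cL$ lies in one which contains a constant field of genus at least $2$. This larger field has a form over $\F$ by the first paragraph, so it is constant by (R). Hence $\cL=k\Omega_{0}$.

Let $\Omega_{0}'$ come from another Frobenius element. Take $\F(Y)\subset\Omega_{0}'$ of genus at least $2$. Since $k(Y)\subset k\Omega_{0}$, (R) gives $\F(Y)\subset\Omega_{0}$. So $\Omega_{0}'=\Omega_{0}$.
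\end{proof}

\begin{proposition}\label{thin}
If $\cL$ is thin, one of the following holds.
\begin{enumerate}
\item For any two marked orbits, of maps $f$ and $g$, the locus of $(x_{0},y_{0})$ is invariant under $(f^{r},g^{s})$ for some $r,s\geq1$.
\item Every marked orbit comes from a map of additive type. For any two of them the locus of $(\tilde{x}_{0},\tilde{y}_{0})$ is a coset in $\Ga^{2}$, and $\pi=\pi'$ if $x_{0}=y_{0}$, up to the choice of origin when $\ell=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{dichotomy}, every marked orbit has $\deg_{s}f\geq2$. Its backward orbit has the same hull as $\cL$. If this hull is not affine, we pass to iterates of general type and get (i) from Proposition \ref{periodic}. If it is affine, we apply Corollary \ref{lift}. The groups attached to the marked orbits are all isogenous. If they are additive we get (ii). Otherwise Proposition \ref{semiabelian} gives (i).
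\end{proof}

\begin{proposition}\label{frobenius}
If $\cL$ is not thin, every marked orbit comes from a map of additive type. The relation \eqref{eqadd} can be chosen so that
\[\tilde{x}_{0}=h+c,\qquad h\in\Omega_{0},\quad c\in k,\]
where either $\ell=1$ or $c\notin\F$.
\end{proposition}

\begin{proof}
If $\deg_{s}f=1$, take $\psi(z)=z^{q}$, $\ell=1$ and $c=0$. Assume that $\deg_{s}f\geq2$. We first observe:
\begin{itemize}
\item[$(*)$] a marked orbit with $f\in\F(z)$ and $x_{0}\in\Omega_{0}$ has $\deg_{s}f=1$.
\end{itemize}
Indeed, two points of the orbit are then of the form $t^{p^{j}}$, with $t$ transcendental over $\F$. So some iterate of $f$ is a power of Frobenius.

By $(*)$ and Lemma \ref{constant}, no iterate of $f$ is of general type. So Corollary \ref{lift} (i) applies. The point $\tilde{x}_{0}$ is a non-constant rational map $X_{k}\rightarrow A$, for some curve $X$ over $\F$ with $\F(X)\subset\Omega_{0}$.

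\underline{Elliptic and multiplicative cases}. Suppose that $A$ is an elliptic curve. Then $\tilde{x}_{0}$ factors through the Jacobian of $X$, up to a translation. Abelian subvarieties and homomorphisms do not change under extension of algebraically closed fields. So $A$ is isogenous to a curve over $\F$, hence is defined over $\F$, and $\tilde{x}_{0}=h+c$ with $h\in A(\Omega_{0})$ and $c\in A(k)$.

Suppose that $A=\Gm$. Since $\deg_{s}\psi\geq2$, the function $\tilde{x}_{0}$ has roots of arbitrarily large order prime to $p$ in $k\Omega_{0}$. So its zeros and poles are branch points of $k\Omega_{0}$, and are defined over $\F$. In additive notation we again get $\tilde{x}_{0}=h+c$.

In both cases $A$ is defined over some $\F_{q}$, and $h$ is a sequence of points of one orbit of $\Fr_{q}$. By Proposition \ref{semiabelian}, the coset $\{(w+c,w);\;w\in A\}$ is invariant under some $(\psi^{r},\Fr_{q}^{s})$. So $\psi$ is bijective, a contradiction.

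\underline{Additive case}. Now $A=\Ga$ and $\psi$ is additive. For each $e$, the equation $\psi^{e}(w)=\tilde{x}_{0}$ has a root in $k\Omega_{0}$. When $(\deg_{s}\psi)^{e}$ exceeds the order of a pole of $\tilde{x}_{0}$, this root generates an extension which is ramified at that pole. So the poles of $\tilde{x}_{0}$ are defined over $\F$, and $\tilde{x}_{0}\in k\otimes_{\F}\Omega_{0}$. The same holds for every $\tilde{x}_{i}$.

Non-zero elements of $\Lambda_{0}$ act bijectively on $\Omega_{0}/\F$. So this is a vector space over the skew field of fractions of $\Lambda_{0}$. Let $(h_{l})$ be a basis. Modulo $k$, we can write
\[\tilde{x}_{i}\equiv\sum_{l}\phi_{i,l}(\epsilon_{i}^{-1}h_{l}),\qquad\phi_{i,l}\in\Lambda,\quad\epsilon_{i}\in\Lambda_{0}\setminus\{0\}.\]
Changing the basis, we may take $\epsilon_{0}=1$. For fixed $i$, the elements $\tau^{e}\epsilon_{i}^{-1}h_{l}$ are linearly independent over $\F$, hence over $k$. So the relation $\psi^{i}(\tilde{x}_{i})=\tilde{x}_{0}$ gives
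\begin{equation}\label{eqore}
\phi_{0,l}\,\epsilon_{i}=\psi^{i}\phi_{i,l}.
\end{equation}

Consider the anti-automorphism $(\sum c_{e}\tau^{e})^{*}=\sum\tau^{-e}c_{e}$ of $\Lambda$. The group $W=\bigcup_{i}\ker(\psi^{*})^{i}\subset k$ is infinite, because $\#\ker\psi^{*}=\deg_{s}\psi\geq2$. Put
\[\cN=\{\phi\in\Lambda\;|\;\phi^{*}(W)\subset\F\}.\]
This is a right $\Lambda_{0}$-module, and $\psi\cN\subset\cN$. By \eqref{eqore}, $\phi_{0,l}^{*}$ maps $\ker(\psi^{*})^{i}$ into $\ker\epsilon_{i}^{*}\subset\F$. So all $\phi_{0,l}$ lie in $\cN$, and $\cN\neq0$.

Choose $\phi\in\cN\setminus\{0\}$ with kernel of minimal size, and let $\phi_{1}\in\cN$. The image of $(\phi^{*},\phi_{1}^{*}):k\rightarrow k^{2}$ is a connected one-dimensional subgroup with infinitely many points over $\F$. So it is isomorphic to $\Ga$ over $\F$. Hence $\phi=\eta\epsilon$ and $\phi_{1}=\eta\epsilon'$, with $\eta\in\cN$ and $\epsilon,\epsilon'\in\Lambda_{0}$. By minimality $\epsilon$ is a unit. Therefore $\cN=\phi\Lambda_{0}$.

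In particular $\psi\phi=\phi\psi_{1}$ with $\psi_{1}\in\Lambda_{0}$. The finite group $\ker\phi$ is stable under $\psi_{1}$, so it lies in $\F$. Thus $\phi\in k^{\times}\Lambda_{0}$. After rescaling the coordinate of $A$, we have $\phi\in\Lambda_{0}$. Then $\psi=\phi\psi_{1}\phi^{-1}$ and all the $\phi_{0,l}$ have coefficients in $\F$. So $\tilde{x}_{0}=h+c$ with $h\in\Omega_{0}$ and $c\in k$. Finally $c\notin\F$, by $(*)$ applied to $\psi$.
\end{proof}

\section{Proof of Theorems}\label{s7}

\subsection{Intersections of orbits}

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $C$ be the curve, and let $I$ be the set of pairs $(m,n)$ with $(f^{m}(a),g^{n}(b))\in C$. Since $C$ is transverse, both orbits are infinite, and $m,n$ tend to infinity along any non-principal ultrafilter $\cU$ on $I$. The elements $x_{0}=(f^{m}(a))$ and $y_{0}=(g^{n}(b))$ of $k^{\cU}$ are transcendental over $k$, and the locus of $(x_{0},y_{0})$ is $C$. Let $\Omega$ be the algebraic closure of $k(x_{0})$ in $k^{\cU}$. We obtain two marked orbits. As $f,g$ are not both of additive type, $\cL$ is thin by Proposition \ref{frobenius}, and we are in case (i) of Proposition \ref{thin}.
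\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Keep the same notation, with $C$ the diagonal, so that $x_{0}=y_{0}$. If $C$ is invariant under $(f^{r},g^{s})$, then $f^{r}=g^{s}$. So we may assume that we are in case (ii) of Proposition \ref{thin}, or in the situation of Proposition \ref{frobenius}. Suppose that one of the maps, say $f$, is not conjugate to an additive polynomial. Then $\ell>1$.

We claim that we can take $\pi=\pi'$. In the thin case this is already known. In the other case, write $\tilde{x}_{0}=h+c$ with $c\notin\F$, and $\tilde{y}_{0}=h'+c'$. The fields $k(\tilde{x}_{0})$ and $k(\tilde{y}_{0})$ are stable under $G$, and so is their intersection. This intersection contains $k(x_{0})=k(\tilde{x}_{0}^{\ell})$, so it is $k(\tilde{x}_{0}^{e})$ for some $e$ dividing $\ell$. If $e>1$, then $G$ preserves the two ramification points $h=\infty$ and $h=-c$, which is false. So $k(\tilde{x}_{0})\subset k(\tilde{y}_{0})$. Hence $\ell'>1$ and $c'\notin\F$, and by symmetry the two fields are equal. In either coordinate, the ramification points over $k(x_{0})$ are $0$ and $\infty$, and only $\infty$ is fixed by $G$. So $\tilde{y}_{0}$ is a scalar multiple of $\tilde{x}_{0}$, and the claim follows by rescaling.

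We now have $\psi^{m}(\tilde{a})=\zeta\psi'^{n}(\tilde{b})$ for infinitely many pairs $(m,n)$, where $\zeta^{\ell}=1$. Replacing $\psi'$ by $\zeta\psi'\zeta^{-1}$ and $\tilde{b}$ by $\zeta\tilde{b}$, we may assume that $\zeta=1$. The degrees of $\psi,\psi'$ are powers of $p$, so by \eqref{eqheight} these pairs lie on finitely many lines. Passing to iterates and forward images, we may assume that $\deg\psi=\deg\psi'$ and that $\psi^{n}(\tilde{a})=\psi'^{n}(\tilde{b})$ for infinitely many $n$.

By Proposition \ref{additive}, $\psi$ and $\psi'$ commute with a common non-linear $\chi\in k\{\tau\}$. Take two solutions $n$ and $n+e$. Then $w=\psi^{n}(\tilde{a})$ lies in the kernel of $\psi^{e}-\psi'^{e}$. If this polynomial is non-zero, its kernel is finite and stable under $\chi$. So $w$ is killed by $P(\chi)$ for some non-zero polynomial $P$ over $\F_{p}$. But the kernel of $P(\chi)$ is finite and stable under $\psi$, while the orbit of $w$ is infinite. Hence $\psi^{e}=\psi'^{e}$, and $f$ and $g$ have a common iterate.
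\end{proof}

\subsection{Return sets}

\begin{proof}[Proof of Theorem \ref{theo3}]
Let $\cR$ be the return set. By Theorem \ref{derksen}, for the first assertion it is enough to show that $\cR$ is a Skolem set. We may treat residue classes separately and discard finitely many times. A morphism $(\Ps^{1})^{N}\rightarrow\Ps^{1}$ factors through a projection, so after iterating we have $\varphi=(f_{1},\cdots,f_{N})$. A coordinate of $a$ with finite orbit may be assumed fixed, and then removed. We may also assume that $C$ is irreducible, that $\cR$ is infinite and that $N\geq2$. Then $C$ is transverse, and the growth of heights shows that all $f_{l}$ have the same degree $q$.

\underline{Linear case}. If $q=1$, lift the $f_{l}$ to matrices. A multihomogeneous equation of $C$, evaluated along the orbit, gives a linear recurrence sequence. So $\cR$ is a Skolem set. We now assume that $q\geq2$.

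\underline{Periodic case}. Suppose that for each $l\geq2$ the projection $C_{l}$ of $C$ to the coordinates $1$ and $l$ is invariant under some $(f_{1}^{r},f_{l}^{s})$. Comparing degrees gives $r=s$. The intersection of the preimages of the $C_{l}$ is finite over the first factor, contains $C$, and is mapped into itself by an iterate of $\varphi$. So $C$ is preperiodic. Along each residue class modulo a suitable integer, the orbit therefore eventually stays in one irreducible curve. This curve either equals $C$ or meets it in a finite set, so $\cR$ is eventually periodic.

If some $f_{l}$ is not of additive type, we take it as $f_{1}$ and apply Theorem \ref{theo2}. This proves the second assertion.

\underline{Additive case}. Suppose that we are not in the periodic case. We show that every non-principal ultrafilter $\cU$ on $\cR$ contains a Skolem set $T\subset\cR$. This is enough. Indeed, if $\cR$ were not a Skolem set, the complements in $\cR$ of its Skolem subsets would lie in a common non-principal ultrafilter.

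As before, the coordinates of the orbit give $N$ marked orbits in one field $\Omega$, and $C$ is the locus of $(f_{l}^{n}(a_{l}))_{l}$. By Propositions \ref{thin} and \ref{frobenius}, they lift to orbits of additive polynomials $\psi_{l}$ of degree $q$. Put $P_{n}=(\psi_{l}^{n}(\tilde{a}_{l}))_{l}\in\Ga^{N}(k)$. The locus $Z$ of the point $(P_{n})\in\Ga^{N}(\Omega)$ projects into $C$. So it suffices to find a Skolem set $T\in\cU$ such that $P_{n}\in Z$ for all $n\in T$.

Suppose that $\cL$ is thin. The projection $Z_{l}$ of $Z$ to the coordinates $1$ and $l$ is a coset. Let $Z'$ be the intersection of the preimages of the $Z_{l}$. By Proposition \ref{additive}, $T'=\{n\;|\;P_{n}\in Z'\}$ is a Skolem set. Now $Z'$ is a translate of a one-dimensional subgroup, so its irreducible components are disjoint, and $Z$ is one of them. Choose a polynomial $H$ equal to $0$ on $Z$ and to $1$ on the others. Let $\mathfrak{m}$ be a maximal ideal in a finitely generated ring over which $H$, $P_{0}$ and the $\psi_{l}$ are defined. Its residue field is finite, so $H(P_{n})$ is eventually periodic modulo $\mathfrak{m}$. We take $T=\{n\in T'\;|\;H(P_{n})\in\mathfrak{m}\}$.

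Suppose finally that $\cL$ is not thin. By Proposition \ref{frobenius} and Lemma \ref{dichotomy}, for almost all $n$ we have
\[\psi_{l}^{n}(\tilde{a}_{l})=t_{l}^{p^{j_{n}}}+c_{l},\qquad1\leq l\leq N,\]
where the $t_{l}$ are transcendental over $\F$. By \eqref{eqheight}, $p^{j_{n}}/q^{n}$ takes finitely many values. Changing the $t_{l}$, we may assume that $p^{j_{n}}=q^{n}$. By Proposition \ref{additive}, the set $T'$ of all $n$ satisfying the $N$ equations $\psi_{l}^{n}(\tilde{a}_{l})=t_{l}^{q^{n}}+c_{l}$ is a Skolem set. The translate $Y=Z-(c_{1},\cdots,c_{N})$ is the locus of a point with coordinates in $\Omega_{0}$, so it is defined over a finite field. The condition $(t_{l}^{q^{n}})_{l}\in Y$ is therefore periodic in $n$. We take for $T$ the set of $n\in T'$ which satisfy it.
\end{proof}

\end{document}
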